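\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\mk}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\newtheorem*{mainthm}{Main theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\title[Classification of hyperpolar actions]{Classification of hyperpolar actions on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify hyperpolar actions of arbitrary cohomogeneity on all symmetric spaces of noncompact type up to orbit equivalence. We also reduce the problem of congruence for these actions to their building blocks.
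\end{abstract}

\maketitle

\section{Introduction}

A proper isometric action of a connected Lie group is \emph{hyperpolar} if some complete connected flat submanifold, called a \emph{section}, meets all the orbits and always does so orthogonally. Such actions generalize the isotropy actions of symmetric spaces, whose sections are the maximal flats. Every action of cohomogeneity one is hyperpolar, with a normal geodesic as a section. One studies these actions up to \emph{orbit equivalence}, that is, up to isometries that carry the orbits of one action onto those of the other.

On irreducible symmetric spaces of compact type, hyperpolar actions were classified by Kollross \cite{Ko02}. Up to orbit equivalence, each of them has cohomogeneity one or is a \emph{Hermann action}, the action of a symmetric subgroup. The reducible case is treated in \cite{Ko17}.

In the noncompact type, the group need not be reductive, and the known results cover three special situations. First, Berndt, D\'iaz-Ramos, and Tamaru \cite{BDT} classified the hyperpolar actions without singular orbits. Second, on irreducible spaces, Koike \cite{Koi} dealt with actions that have a totally geodesic orbit, and Kollross \cite{Ko11} with actions of reductive algebraic groups. Third, cohomogeneity-one actions were classified by Sanmart\'in-L\'opez and Solonenko \cite{SS}, who completed a program developed in \cite{BB,BT03,BT04,BT07,BT13,DDR,DDO}. More recently, Otero, Solonenko, and Tamaru \cite{OST} studied cohomogeneity one on spaces of mixed type, and D\'iaz-Ramos and Lorenzo-Naveiro \cite{DL} classified polar homogeneous foliations in rank one. To our knowledge, the classification of hyperpolar actions in the noncompact type has remained open (see the survey \cite{DDS}). We obtain it here, with no restriction on the space, the group, or the cohomogeneity.

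The statement needs some notation, for which we follow \cite{SS}; see Section~\ref{sec:prelim} for details. Let $M=G/K$ be a symmetric space of noncompact type with $G=I^0(M)$. Fix a base point $o$ and an Iwasawa decomposition $\mk g=\mk k\oplus\mk a\oplus\mk n$ with simple roots $\Lambda$. Write $K_0=Z_K(\mk a)$. A subset $\Psi\subseteq\Lambda$ determines a parabolic subalgebra $\mk q_\Psi=\mk l_\Psi\oplus\mk n_\Psi$ with graded nilradical $\mk n_\Psi=\bigoplus_{d\ge1}\mk n^d_\Psi$. It also determines the subspace $\mk a_\Psi=\bigcap_{\alpha\in\Psi}\ker\alpha$ and a boundary component $B_\Psi=G'_\Psi\cdot o$ with isometry Lie algebra $\mk g'_\Psi$.

We call a subalgebra $\mk h\subset\mk g$ a \emph{block} if it is of one of the following four types.
\begin{enumerate}[(a)]
\item $\mk h$ is the fixed-point algebra of an involutive automorphism $\sigma\ne\mathrm{id}$ of $\mk g$. Here $\mk g$ is either simple or the sum of two simple ideals interchanged by $\sigma$.
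\item The pair $(\mk g,\mk h)$ is isomorphic to one of
\[
(\mk{so}(3,4),\mk g_2^2),\quad(\mk{so}(7,\C),\mk g_2(\C)),\quad(\mk g_2^2,\mk{su}(1,2)),\quad(\mk g_2^2,\mk{sl}(3,\R)),\quad(\mk g_2(\C),\mk{sl}(3,\C)),
\]
with the standard embeddings, where $\mk g_2^2$ is the split real form of $\mk g_2(\C)$.
\item $\Lambda=\{\alpha\}$ and $\mk h=N_{\mk k_0}(\mk v)\oplus\mk a\oplus(\mk n\ominus\mk v)$. Here $\mk v\subseteq\mk g_\alpha$ is a line, or a nonzero subspace on whose unit sphere $N_{K_0}(\mk v)$ acts transitively.
\item $\mk g$ is $\mk g_2^2$ or $\mk g_2(\C)$, and $\mk h=\mk l_\Phi\oplus\mk n_\Phi^2\oplus\mk n_\Phi^3$, where $\Phi$ consists of the long simple root.
\end{enumerate}
All four types are explicitly known. The involutions in (a) were listed by Berger. The pairs in (b) come from \cite{BT04}, the subspaces in (c) are classified in \cite{BB,BT07,DDR}, and the two examples in (d) come from \cite{BT13}. Blocks of types (b)--(d) give actions of cohomogeneity one.

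A \emph{datum} $\D=(\Psi,H_\Psi,V)$ for $M$ consists of:
\begin{itemize}
\item a possibly empty set $\Psi\subseteq\Lambda$, partitioned into mutually orthogonal nonempty subsets $\Psi_1,\dots,\Psi_m$;
\item a product $H_\Psi=H_1\cdots H_m$, where $H_i\subset G'_{\Psi_i}$ is a connected subgroup whose Lie algebra is a block in $\mk g'_{\Psi_i}$;
\item a linear subspace $V\subseteq\mk a_\Psi$.
\end{itemize}
To it we attach the group $H_\D=H_\Psi\exp(V)N_\Psi\subseteq G$.

\begin{mainthm}
Let $M$ be a symmetric space of noncompact type, and let $H$ be a connected Lie group acting properly and isometrically on $M$. The action is hyperpolar if and only if it is orbit-equivalent to the action of $H_\D$ for some datum $\D$. The equivalence can be realized by an element of $G$. The cohomogeneity of $H_\D$ equals $\dim\mk a_\Psi-\dim V+\sum_i c_i$, where $c_i\ge1$ is the cohomogeneity of $H_i$ on $B_{\Psi_i}$.
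\end{mainthm}

The classification of \cite{SS} is the case of cohomogeneity one. There, either $\Psi=\varnothing$ and $V$ is a hyperplane in $\mk a$, or $V=\mk a_\Psi$ and there is a single block, with $c_1=1$. The foliations of \cite{BDT} are obtained when all blocks are of type (c) with $\dim\mk v=1$. Our proof uses neither of these two classifications, so it also gives a new and much shorter proof of the former. The classification results we do use are those of \cite{Ko02} and \cite{BT04}, and they enter only in Section~\ref{sec:tg}.

As an illustration, take $M=\mathrm{SL}(n,\R)/\mathrm{SO}(n)$. Start with a subalgebra of block upper triangular matrices, with diagonal blocks of sizes $n_1,\dots,n_s$. Each $\mk{sl}(n_i,\R)$ with $n_i\ge2$ is either replaced by a proper symmetric subalgebra or coupled diagonally with one other factor of the same size. The center of the Levi factor is replaced by an arbitrary subspace. Up to orbit equivalence, this recipe yields exactly the hyperpolar actions on $M$.

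The strategy of the proof is as follows. We enlarge $H$ as far as possible without changing its orbits. The enlarged group contains the unipotent radical of its algebraic hull, so it sits well inside a parabolic subgroup. We then exploit one elementary fact: orthogonal submodules of a slice representation of a hyperpolar action commute in $\mk g$. This pushes the nilpotent part of the normal space into $\mk n_\Phi^1$ and breaks the action into mutually orthogonal pieces. Each piece either has a totally geodesic orbit or comes from a version, in arbitrary cohomogeneity, of the nilpotent construction of \cite{BT13}. A short argument with roots disposes of the second kind.

Our second result concerns the \emph{problem of congruence}, which asks when two actions on the list are orbit-equivalent. It was left open in \cite{SS} already in cohomogeneity one; for codimension-one foliations, see \cite{BT03,So}. Let $F$ be the group of isometries of $M$ that fix $o$ and normalize $\mk a$ and $\mk n$. It acts on $\Lambda$ by symmetries of the Dynkin diagram.

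\begin{thmA}\label{thm:A}
Let $\D=(\Psi,H_\Psi,V)$ and $\D'=(\Psi',H'_{\Psi'},V')$ be data for $M$. The actions of $H_\D$ and $H_{\D'}$ are orbit-equivalent if and only if there is $\varphi\in F$ such that $\varphi(\Psi)=\Psi'$, $\Ad(\varphi)V=V'$, and some element of $G'_{\Psi'}$ maps the orbits of $\varphi H_\Psi\varphi^{-1}$ in $B_{\Psi'}$ onto those of $H'_{\Psi'}$.
\end{thmA}

The identity component $F^0=K_0^0$ acts trivially on $\mk a$ and by inner automorphisms on each $\mk g'_\Psi$, so only the finite group $F/F^0$ matters here. In particular, the pair $(\Psi,V)$, taken up to symmetries of the Dynkin diagram, is an invariant of the action. What remains of the problem of congruence is to list the blocks up to equivalence by inner automorphisms, together with the action of $F/F^0$ on them. We do not tabulate this.

Section~\ref{sec:prelim} contains the preliminaries. Section~\ref{sec:hyp} collects the basic properties of hyperpolar actions and shows that each $H_\D$ acts hyperpolarly. In Section~\ref{sec:split}, we split an arbitrary hyperpolar action into pieces. These are classified in Sections~\ref{sec:tg} and~\ref{sec:nc}, and the latter ends with the proof of the Main theorem. Theorem~\ref{thm:A} is proved in Section~\ref{sec:cong}.

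\section{Preliminaries}\label{sec:prelim}

General references for this section are \cite[Ch.~VI, VII]{Kn} and \cite[Sect.~2]{SS}.

\subsection{Symmetric spaces of noncompact type}

Let $\mk g=\mk k\oplus\mk p$ be the Cartan decomposition at $o$ and $\theta$ the Cartan involution. We identify $\mk p$ with $T_oM$ and write $Z^*$ for the Killing field of $Z\in\mk g$. The metric of $M$ is induced by an invariant form $B$ on $\mk g$ that is a positive multiple of the Killing form on each simple ideal. These multiples may be arbitrary. Unless stated otherwise, orthogonality and the symbol $\ominus$ refer to the inner product $\ip XY=-B(X,\theta Y)$, which satisfies
\begin{equation}\label{eq:adj}
\ip{[X,Y]}{Z}=-\ip{Y}{[\theta X,Z]}.
\end{equation}
Thus, if a $\theta$-stable subspace of $\mk g$ normalizes a subspace, it also normalizes the orthogonal complement.

Let $\Sigma$ be the restricted root system, $\mk g_\lambda$ the root spaces, $H_\lambda\in\mk a$ the vector dual to $\lambda$, and $s_\lambda$ the root reflections. For nonzero $X\in\mk g_\lambda$, the vectors $X,\theta X,H_\lambda$ span a copy of $\mk{sl}(2,\R)$. Its representation on $\bigoplus_k\mk g_{\mu+k\lambda}$ gives the following.

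\begin{lem}\label{lem:sl2}
Let $\lambda,\mu\in\Sigma$ and $0\neq X\in\mk g_\lambda$, and put $k=2\ip\mu\lambda/\ip\lambda\lambda$.
\begin{enumerate}[\normalfont(a)]
\item If $k<0$, then $\ad(X)^{-k}\colon\mk g_\mu\to\mk g_{s_\lambda\mu}$ is an isomorphism. In particular, $\ad(X)$ is injective on $\mk g_\mu$.
\item If $k=0$ and $Y\in\mk g_\mu$ satisfies $[\theta X,Y]=0$, then $[X,Y]=0$.
\item $\ad(\theta X)^2\mk g_\lambda=\mk g_{-\lambda}$.
\end{enumerate}
\end{lem}

\subsection{Parabolic subalgebras and subgroups}

Let $\Phi\subseteq\Lambda$ generate the root subsystem $\Sigma_\Phi$, with Weyl group $W_\Phi$. We use the following objects and facts.
\begin{itemize}
\item $\mk l_\Phi=Z_{\mk g}(\mk a_\Phi)$ and $\mk n_\Phi=\bigoplus_{\lambda\in\Sigma^+\setminus\Sigma_\Phi}\mk g_\lambda$. The \emph{degree} of a root is the sum of its coefficients over $\Lambda\setminus\Phi$, and $\mk n_\Phi^d$ is the sum of the root spaces of degree $d$.
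\item $\mk g'_\Phi$ is generated by the $\mk g_\lambda$ with $\lambda\in\Sigma_\Phi$. Its simple ideals correspond to the connected components of $\Phi$. We have a direct sum of ideals $\mk l_\Phi=\mk c_\Phi\oplus\mk g'_\Phi\oplus\mk a_\Phi$, where $\mk c_\Phi=Z_{\mk k_0}(\mk g'_\Phi)$.
\item $\mk a^\Phi=\mk a\cap\mk g'_\Phi$, $\mk n^\Phi=\mk n\cap\mk g'_\Phi$, $\mk b_\Phi=\mk p\cap\mk g'_\Phi$, and $\mk f_\Phi=\mk p\cap\mk l_\Phi=\mk b_\Phi\oplus\mk a_\Phi$. The space $\mk f_\Phi$ contains $\mk a$ and generates $\mk g'_\Phi\oplus\mk a_\Phi$.
\item $G'_\Phi$, $A_\Phi$, $N_\Phi$ are the corresponding connected subgroups, and $Q_\Phi=N_G(\mk q_\Phi)=G'_\Phi A_\Phi N_\Phi K_0$.
\item The horospherical decomposition gives a projection $\pi_\Phi\colon M\to B_\Phi\times A_\Phi$ whose fibers are the $N_\Phi$-orbits. It is equivariant for $G'_\Phi$ and $A_\Phi$, each acting on its own factor, and invariant under $\exp(\mk c_\Phi)$.
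\item For any base point, every parabolic subalgebra $\mk q$ equals $\mk q_\Phi$ for suitable $\mk a$, $\Lambda$, $\Phi$, and then $\mk q\cap\theta\mk q=\mk l_\Phi$. For fixed $\mk a$ and $\Lambda$, distinct $\mk q_\Phi$ are not conjugate under $G$, and every subalgebra containing one of them is again of this form.
\end{itemize}

For $\alpha\in\Lambda\setminus\Phi$, let $\mk n_\Phi^{(\alpha)}$ be the sum of the $\mk g_\lambda$ with $\lambda\in\alpha+\operatorname{span}\Phi$. These are the $\mk a_\Phi$-weight spaces of $\mk n_\Phi^1$. Since the simple root spaces generate $\mk n$, we have
\begin{equation}\label{eq:gen}
\mk n_\Phi^{(\alpha)}=\mk g_\alpha\oplus[\mk n^\Phi,\mk n_\Phi^{(\alpha)}],\qquad\mk n_\Phi^d=[\mk n_\Phi^1,\mk n_\Phi^{d-1}]\quad(d\ge2).
\end{equation}

\begin{lem}\label{lem:lowest}
A nonzero $\mk f_\Phi$-invariant subspace $\mk v\subseteq\mk n_\Phi^{(\alpha)}$ is the sum of its intersections with the root spaces, and $\mk v\cap\mk g_\mu\ne0$ for all $\mu\in W_\Phi\alpha$.
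\end{lem}

\begin{proof}
The subspace is invariant under $\mk a$ and $\mk g'_\Phi$, which gives the first claim. A nonzero root vector $X\in\mk v$ of least height is annihilated by $\theta\mk n^\Phi$. By \eqref{eq:adj} and \eqref{eq:gen}, it lies in $\mk g_\alpha$. By Lemma~\ref{lem:sl2}(a), the set of weights of $\mk v$ is $W_\Phi$-invariant.
\end{proof}

\subsection{Algebraic subalgebras}

We regard $\mk g\cong\ad\mk g$ as a real algebraic Lie algebra and use three classical results.
\begin{enumerate}[(A1)]
\item The algebraic hull $\mk e$ of a subalgebra $\mk h\subseteq\mk g$ satisfies $[\mk e,\mk e]=[\mk h,\mk h]$. It splits as $\mk e=\widehat{\mk r}\oplus\mk u$, where $\widehat{\mk r}$ is a reductive algebraic subalgebra and $\mk u$ is an ideal consisting of nilpotent elements (Chevalley; see \cite{OV}).
\item A reductive algebraic subalgebra of $\mk g$ is stable under some Cartan involution (Mostow \cite{Mo}; see also \cite[Ch.~6]{OV}).
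\item If a subalgebra $\mk u$ consists of nilpotent elements, then some parabolic subalgebra, possibly $\mk g$, contains $N_{\mk g}(\mk u)$ and has $\mk u$ in its nilradical (Borel and Tits \cite{BoT}).
\end{enumerate}

\section{Hyperpolar actions}\label{sec:hyp}

Passing to the image in $G$, we assume from now on that $H$ is a closed connected subgroup of $G$. We write $\mk h_o=\mk h\cap\mk k$ for its isotropy algebra. The tangent space $T$ of $H\cdot o$ at $o$ is the projection of $\mk h$ to $\mk p$, and the normal space is $\nu=\mk p\ominus T$.

\subsection{The slice representation}

Let $\mk s\subseteq\mk p$ be abelian. For $Z\in\mk g$ and $\xi,\eta\in\mk s$, the inner product of $Z^*$ at $\exp(\eta)\cdot o$ with the translate of $\xi$ by $\exp(\eta)$ equals
\begin{equation}\label{eq:const}
B(\Ad(\exp(-\eta))Z,\xi)=B(Z,\xi).
\end{equation}
Part (a) of the next proposition is a form of the usual criterion for hyperpolarity (cf.\ \cite{HPTT,BDT}). The last sentence of part (b) can also be derived from Dadok's description of reducible polar representations \cite{Da}.

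\begin{prop}\label{prop:slice}
\begin{enumerate}[\normalfont(a)]
\item $H$ acts hyperpolarly if and only if $\mk s=\nu\ominus[\mk h_o,\xi]$ is abelian for some $\xi\in\nu$. In this case, $\exp(\mk s)\cdot o$ is a section.
\item Suppose that $H$ acts hyperpolarly. If $X,Y\in\nu$ and $Y\perp[\mk h_o,X]$, then $[X,Y]=0$. In particular, mutually orthogonal $\mk h_o$-invariant subspaces of $\nu$ commute.
\end{enumerate}
\end{prop}

\begin{proof}
Sections are totally geodesic. The slice representation of a polar action at any point is polar, and its sections are the tangent spaces to the sections through that point \cite{PT}. So if $H$ acts hyperpolarly, the representation of $H_o$ on $\nu$ is polar with abelian sections. Applying the same theorem to this representation, we see that $\nu\ominus[\mk h_o,X]$ is the union of the sections containing $X$. For regular $X$, it is a single section. This proves (b) and the necessity in (a).

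Conversely, let $\mk s$ be abelian. Maximizing $\ip{\Ad(k)Y}{\xi}$ over $k\in H_o$ shows that $\mk s$ meets the $H_o$-orbit of every $Y\in\nu$. Hence the flat $\exp(\mk s)\cdot o$ meets every $H$-orbit, and it does so orthogonally by \eqref{eq:const}.
\end{proof}

We call $H$ \emph{saturated} if it is the identity component of the group of all isometries that preserve each $H$-orbit. That identity component is closed and has the same orbits as $H$, so saturation can always be assumed.

\begin{lem}\label{lem:sat}
Let $H$ be saturated and act hyperpolarly.
\begin{enumerate}[\normalfont(a)]
\item If a subalgebra $\mk h'\supseteq\mk h$ has the same projection to $\mk p$ as $\mk h$, then $\mk h'=\mk h$.
\item If $Z\in\mk g$ normalizes $\mk h$ and either is nilpotent or lies in $\mk k$, then $Z\in\mk h$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S=\exp(\mk s)\cdot o$ be a section and $h\in H$. By \eqref{eq:const}, the component of $Z^*$ tangent to $hS$ has constant length $|\pr_{\mk s}\Ad(h^{-1})Z|$ along $hS$. Suppose this vanishes for all $h$. Then $Z^*$ is tangent to all principal orbits, so its flow preserves them. By continuity and properness, the flow preserves every orbit, and hence $Z\in\mk h$.

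In (a), this applies to each $Z\in\mk h'$, because $\Ad(h^{-1})Z\in\mk h'$ and $\mk h'\perp\mk s$.

In (b), we have $\Ad(h^{-1})Z-Z\in\mk h$, so the length in question is $|\pr_{\mk s}Z|$ for every $h$. The sections $hS$ cover $M$, so $|Z^*|\ge|\pr_{\mk s}Z|$ everywhere. It remains to see that $\inf|Z^*|=0$. This is clear if $Z\in\mk k$. If $Z$ is nilpotent, the Jacobson--Morozov theorem provides $X$ with $[X,Z]=2Z$. Then $|Z^*|$ decays like $e^{-2t}$ along the curve $\exp(tX)\cdot o$.
\end{proof}

\subsection{Types of hyperpolar actions}

\begin{lem}\label{lem:blocks}
The connected subgroup defined by a block is closed, and it acts hyperpolarly and nontransitively.
\end{lem}

\begin{proof}
For types (b)--(d), the group is closed and has cohomogeneity one by \cite{BT04,BB,BT03,BT13}. In type (a), the group is closed, and we choose $o$ so that $\theta$ commutes with $\sigma$.

Let $\mk g$ be simple. Then $\nu=\{X\in\mk p\mid\sigma X=-X\}$ is a nonzero Lie triple system with $[\nu,\nu]\subseteq\mk h_o$. Take $\xi\in\nu$ whose centralizer in $\nu$ is abelian. Any $Y\in\nu\ominus[\mk h_o,\xi]$ is orthogonal to $[[\xi,Y],\xi]$, so $[\xi,Y]=0$. Thus Proposition~\ref{prop:slice}(a) applies.

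Otherwise, $\mk h$ is the diagonal in $\mk g_1\oplus\mk g_1$, and $\nu=\{(X,-cX)\mid X\in\mk p_1\}$ for a constant $c>0$ depending on the metric. Let $\xi=(X,-cX)$ with $X$ regular in a maximal abelian subspace $\mk a_1\subset\mk p_1$. Then $\nu\ominus[\mk h_o,\xi]=\{(Y,-cY)\mid Y\in\mk a_1\}$ is abelian.
\end{proof}

The next lemma combines products with the canonical extension of \cite{BT13}; compare \cite{BDT,DV}.

\begin{lem}\label{lem:ext}
Let $\Psi=\Psi_1\sqcup\dots\sqcup\Psi_m$ be a partition into mutually orthogonal subsets, let $H_i\subseteq G'_{\Psi_i}$ be closed connected subgroups, and let $V\subseteq\mk a_\Psi$. Put $H=H_1\cdots H_m\exp(V)N_\Psi$ and $E=\mk a_\Psi\ominus V$.
\begin{enumerate}[\normalfont(a)]
\item $H$ is closed. Its orbits are the preimages under $\pi_\Psi$ of the sets $H_1p_1\times\dots\times H_mp_m\times a\exp(V)$, where $p_i\in B_{\Psi_i}$ and $a\in A_\Psi$. The subgroup with Lie algebra $\mk c_\Psi\oplus\mk h$ has the same orbits.
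\item $H$ acts hyperpolarly if and only if each $H_i$ acts hyperpolarly on $B_{\Psi_i}$. The cohomogeneity of $H$ is $\dim E$ plus the sum of those of the $H_i$.
\item If $H_i$ is transitive on $B_{\Psi_i}$, then deleting $\Psi_i$ and $H_i$ and replacing $V$ by $V\oplus\mk a^{\Psi_i}$ does not change the orbits.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the Langlands decomposition and the properties of $\pi_\Psi$. For (b), let $\nu_i\subseteq\mk b_{\Psi_i}$ be the normal space of $H_i\cdot o$. Then
\begin{equation}\label{eq:normal}
\nu=\nu_1\oplus\dots\oplus\nu_m\oplus E,\qquad\mk h_o=\textstyle\bigoplus_i(\mk h_i\cap\mk k).
\end{equation}
The subalgebras $\mk g'_{\Psi_i}$ and $\mk a_\Psi$ commute with each other, so the criterion of Proposition~\ref{prop:slice}(a) can be checked factor by factor. The change in (c) replaces $\mk h_i$ by $\mk a^{\Psi_i}\oplus\mk n^{\Psi_i}$, which is also transitive on $B_{\Psi_i}$.
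\end{proof}

\section{Splitting a hyperpolar action}\label{sec:split}

\subsection{The position in a parabolic subalgebra}

\begin{prop}\label{prop:position}
Let $H$ be saturated and act hyperpolarly. For suitable $o$, $\mk a$, $\Lambda$, and $\Phi\subseteq\Lambda$, we have $\mk h=\mk r\oplus\mk u$, where $\mk u\subseteq\mk n_\Phi$ is an ideal of $\mk h$ and $\mk r\subseteq\mk l_\Phi$ is a $\theta$-stable subalgebra with
\begin{equation}\label{eq:rp}
\mk r\cap\mk p=(\mk r\cap\mk b_\Phi)\oplus(\mk r\cap\mk a_\Phi).
\end{equation}
\end{prop}

\begin{proof}
Decompose the algebraic hull of $\mk h$ as $\mk e=\widehat{\mk r}\oplus\mk u$ by (A1). By (A2), we can choose $o$ so that $\widehat{\mk r}$ is $\theta$-stable. As $\mk e$ normalizes $\mk h$, Lemma~\ref{lem:sat}(b) shows that $\mk h$ contains $\mk u$ and $\widehat{\mk r}\cap\mk k$. Therefore $\mk h=\mk r\oplus\mk u$, where $\mk r=\mk h\cap\widehat{\mk r}$ is $\theta$-stable.

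By (A3), some parabolic subalgebra contains $\mk h$ and has $\mk u$ in its nilradical. Take one of least dimension and write it as $\mk q_\Phi$. Then $\mk r\subseteq\mk q_\Phi\cap\theta\mk q_\Phi=\mk l_\Phi$.

The algebra $\mk r$ is the sum of $[\mk r,\mk r]$ and its center, both $\theta$-stable, and $[\mk r,\mk r]\cap\mk p\subseteq\mk b_\Phi$. Suppose a central element $Z\in\mk r\cap\mk p$ were not in $\mk a_\Phi$. Then $\mk n_\Phi$ and the eigenspaces of $\ad(Z)$ in $\mk l_\Phi$ with nonnegative eigenvalues would span a smaller parabolic subalgebra with the same two properties. This proves \eqref{eq:rp}.
\end{proof}

\subsection{The splitting}

Suppose for the moment that $\mk g$ is simple and $\Phi=\Lambda\setminus\{\alpha\}$. Let $\mk v\subseteq\mk n_\Phi^1$ be a nonzero $\mk f_\Phi$-invariant subspace. Its normalizer in $\mk l_\Phi$ contains $\mk f_\Phi=\mk l_\Phi\cap\mk p$ and is therefore $\theta$-stable. Hence
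\[
\mk h_{\alpha,\mk v}=N_{\mk l_\Phi}(\mk v)\oplus(\mk n_\Phi\ominus\mk v)
\]
is a subalgebra, with normal space $(1-\theta)\mk v$. We say that it is \emph{of nilpotent type}. We now return to an arbitrary $\mk g$.

\begin{prop}\label{prop:split}
Let $H$ be saturated and act hyperpolarly. For suitable $o$, $\mk a$, and $\Lambda$, there are mutually orthogonal subsets $\Phi_0$ and $\Psi_\alpha$ $(\alpha\in J)$ of $\Lambda$, with union $\Psi$, and a subspace $V\subseteq\mk a_\Psi$ such that
\begin{equation}\label{eq:split}
\mk h=\mk c_\Psi\oplus\mk h_0\oplus\bigoplus_{\alpha\in J}\mk h_\alpha\oplus V\oplus\mk n_\Psi .
\end{equation}
Here $\mk h_0\subseteq\mk g'_{\Phi_0}$ is a $\theta$-stable subalgebra, each $\Psi_\alpha$ is connected, and $\mk h_\alpha\subset\mk g'_{\Psi_\alpha}$ is of nilpotent type. The corresponding groups are saturated and act hyperpolarly on their boundary components.
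\end{prop}

\begin{proof}
Write $\mk h=\mk r\oplus\mk u$ as in Proposition~\ref{prop:position}. Put $\mk v=\mk n_\Phi\ominus\mk u$ and $\nu_{\mk f}=\mk f_\Phi\ominus(\mk r\cap\mk p)$. Then $\mk h_o=\mk r\cap\mk k$, and
\[
\nu=\nu_{\mk f}\oplus(1-\theta)\mk v
\]
is an orthogonal decomposition into $\mk h_o$-invariant subspaces. Note that $1-\theta$ is an $\mk h_o$-equivariant homothety on $\mk n_\Phi$.

\smallskip\noindent\textsc{Step 1}: \emph{$\mk v$ is $\mk f_\Phi$-invariant.} Let $Z\in\nu_{\mk f}$ and $X\in\mk v$. By Proposition~\ref{prop:slice}(b),
\[
0=[Z,X-\theta X]=[Z,X]+\theta[Z,X].
\]
Since $[Z,X]\in\mk n_\Phi$, we obtain
\begin{equation}\label{eq:kill}
[\nu_{\mk f},\mk v]=0.
\end{equation}
The $\theta$-stable algebra $\mk r$ normalizes $\mk u$ and hence $\mk v$. Thus $\mk f_\Phi=(\mk r\cap\mk p)\oplus\nu_{\mk f}$ normalizes $\mk v$, and consequently also $\mk u$.

\smallskip\noindent\textsc{Step 2}: \emph{$\mk v\subseteq\mk n_\Phi^1$.} By Step 1, both $\mk v$ and $\mk u$ are sums of $\mk a_\Phi$-weight spaces, and in particular they are graded. The weight spaces of $\mk v$ are mutually orthogonal and $\mk h_o$-invariant. If $X,Y\in\mk v$ have different weights $\mu,\mu'$, then $[X-\theta X,Y-\theta Y]=0$ by Proposition~\ref{prop:slice}(b). The four terms of this bracket have the distinct weights $\pm\mu\pm\mu'$. Therefore
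\begin{equation}\label{eq:weights}
[X,Y]=[\theta X,Y]=0\quad\text{for $X,Y\in\mk v$ of different $\mk a_\Phi$-weights.}
\end{equation}
Now let $Y\in\mk v\cap\mk n_\Phi^d$ with $d\ge2$, and take $X\in\mk n_\Phi^1$ and $X'\in\mk n_\Phi^{d-1}$. If $X$ or $X'$ lies in $\mk v$, then $Y\perp[X,X']$ by \eqref{eq:adj} and \eqref{eq:weights}. If both lie in $\mk u$, then $[X,X']\in\mk u$ is again orthogonal to $Y$. By \eqref{eq:gen}, we get $Y=0$.

Thus $\mk v=\bigoplus_{\alpha\in J}\mk v^{(\alpha)}$ for some $J\subseteq\Lambda\setminus\Phi$, with $0\ne\mk v^{(\alpha)}\subseteq\mk n_\Phi^{(\alpha)}$. By Lemma~\ref{lem:lowest}, $\mk v\cap\mk g_\alpha\ne0$ for each $\alpha\in J$. Let $\Psi_\alpha$ be the connected component of $\Phi\cup\{\alpha\}$ that contains $\alpha$. Roots have connected support, so $\mk n_\Phi^{(\alpha)}\subset\mk g'_{\Psi_\alpha}$.

\smallskip\noindent\textsc{Step 3}: \emph{the sets $\Psi_\alpha$ are mutually orthogonal.} Otherwise, the Dynkin diagram contains a path $\alpha,\beta_1,\dots,\beta_k,\alpha'$ with $k\ge0$, all $\beta_i\in\Phi$, and distinct $\alpha,\alpha'\in J$. Each vertex after the first has negative inner product with the sum of the preceding ones. Start with a nonzero vector in $\mk v\cap\mk g_\alpha$ and bracket it successively with nonzero vectors in $\mk g_{\beta_1},\dots,\mk g_{\beta_k}$. By Lemma~\ref{lem:sl2}(a), the result is a nonzero vector in $\mk v^{(\alpha)}$ whose bracket with any nonzero vector in $\mk v\cap\mk g_{\alpha'}$ is nonzero. This contradicts \eqref{eq:weights}.

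Put $\Phi_0=\Phi\setminus\bigcup_\alpha\Psi_\alpha$ and $\Psi=\Phi\cup J$. Then $\Phi_0$ is orthogonal to each $\Psi_\alpha$, and
\begin{equation}\label{eq:levi}
\mk l_\Phi=\mk c_\Psi\oplus\mk g'_{\Phi_0}\oplus\bigoplus_{\alpha\in J}(\mk l_\Phi\cap\mk g'_{\Psi_\alpha})\oplus\mk a_\Psi,\qquad
\mk n_\Phi=\bigoplus_{\alpha\in J}(\mk n_\Phi\cap\mk g'_{\Psi_\alpha})\oplus\mk n_\Psi .
\end{equation}

\smallskip\noindent\textsc{Step 4}: \emph{$\nu_{\mk f}=\nu_0\oplus E$ with $\nu_0\subseteq\mk b_{\Phi_0}$ and $E\subseteq\mk a_\Psi$.} By Step 1, the centralizer of $\mk v$ in $\mk g'_\Phi\oplus\mk a_\Phi$ is an ideal. It is therefore a sum of simple ideals and a subspace of $\mk a_\Phi$. A component of $\Phi$ outside $\Phi_0$ contains a root $\beta$ adjacent to some $\alpha\in J$, and $\mk g_\beta$ does not centralize $\mk v\cap\mk g_\alpha$, by Lemma~\ref{lem:sl2}(a). An element of $\mk a_\Phi$ that centralizes $\mk v$ is annihilated by every $\alpha\in J$. Hence the centralizer lies in $\mk g'_{\Phi_0}\oplus\mk a_\Psi$. The claim now follows from \eqref{eq:kill} and \eqref{eq:rp}.

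\smallskip\noindent\textsc{Step 5}: \emph{conclusion.} The space $T_0=\mk b_{\Phi_0}\ominus\nu_0=\mk r\cap\mk b_{\Phi_0}$ is a Lie triple system. Put
\[
\mk h_0=N_{\mk k\cap\mk g'_{\Phi_0}}(T_0)\oplus T_0,\qquad\mk h_\alpha=\mk h_{\alpha,\mk v^{(\alpha)}}\subset\mk g'_{\Psi_\alpha},\qquad V=\mk a_\Psi\ominus E.
\]
Let $\mk h'$ be the right-hand side of \eqref{eq:split}. It is a subalgebra with normal space $\nu$, and by \eqref{eq:levi} it contains $\mk u$ and $\mk r\cap\mk p$. An element of $\mk r\cap\mk k$ normalizes $T_0$ and each $\mk v^{(\alpha)}$. So do its components with respect to \eqref{eq:levi}, because the summands commute. Therefore $\mk h\subseteq\mk h'$, and Lemma~\ref{lem:sat}(a) gives $\mk h=\mk h'$.

The groups defined by $\mk h_0=\mk h\cap\mk g'_{\Phi_0}$ and $\mk h_\alpha=\mk h\cap\mk g'_{\Psi_\alpha}$ are closed, and they act hyperpolarly by Lemma~\ref{lem:ext}(b). They are saturated, since otherwise Lemma~\ref{lem:ext}(a) would let us enlarge $H$ without changing its orbits.
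\end{proof}

\section{Actions with a totally geodesic orbit}\label{sec:tg}

If $\mk h$ is $\theta$-stable, then $H\cdot o$ is totally geodesic. We will use the following two classification results.
\begin{enumerate}[(B1)]
\item A hyperpolar action of cohomogeneity at least two on an irreducible symmetric space of compact type is orbit-equivalent to a Hermann action (\cite{Ko02}; see the formulation in \cite{Ko17}).
\item Let $M$ be irreducible and of noncompact type. A totally geodesic singular orbit of a cohomogeneity-one action on $M$ is either reflective or the singular orbit of a block of type (b) \cite{BT04}.
\end{enumerate}
Here \emph{reflective} means that the tangent and normal spaces are both Lie triple systems. For irreducible $M$, the next proposition is essentially contained in \cite{Koi,Ko11}, and we use the duality argument of \cite{Ko11}. The reduction to that case has counterparts in \cite{Ko17,DDO}.

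\begin{prop}\label{prop:tg}
Let $H$ be saturated and act hyperpolarly, and let $\mk h$ be $\theta$-stable. Then $\mk g$ is a direct sum of ideals such that $H$ has the orbits of a product action, each factor of which is transitive or given by a block of type {\normalfont(a)} or {\normalfont(b)}.
\end{prop}

\begin{proof}
We have $T=\mk h\cap\mk p$, and Lemma~\ref{lem:sat}(a) gives
\begin{equation}\label{eq:NT}
\mk h=N_{\mk k}(T)\oplus T.
\end{equation}

\smallskip\noindent\textsc{Step 1}: \emph{reduction to simple $\mk g$.} Let $\mk g_i=\mk k_i\oplus\mk p_i$ be the simple ideals of $\mk g$ and $\pr_i$ the projections onto them. Put
\[
\nu_i=\nu\cap\mk p_i,\qquad\nu'=\nu\ominus\textstyle\bigoplus_i\nu_i,\qquad D_i=\pr_i\nu'.
\]
By Proposition~\ref{prop:slice}(b), $\nu_i$ commutes with $\nu'$, and hence with $D_i$. Taking orthogonal complements, we find
\[
\mk p_i=\pr_iT\oplus\nu_i,\qquad\pr_iT=(T\cap\mk p_i)\oplus D_i.
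\]
The orthogonal complement of the ideal $\mk h\cap\mk g_i$ in $\pr_i\mk h$ is thus a $\theta$-stable ideal with $\mk p$-part $D_i$. It follows that $D_i+[D_i,D_i]$ is an ideal of $\pr_i\mk h$. It is also centralized by $\nu_i$, so it is normalized by all of $\mk p_i$. Hence it is $0$ or $\mk g_i$.

In the first case, $\pr_iT\subseteq T$, and $\mk h\cap\mk g_i$ splits off from $\mk h$ as a direct factor by \eqref{eq:NT}. In the second case, $\pr_i\mk h=\mk g_i$ and $\mk h\cap\mk g_i=0$. After removing the factors of the first kind, we are left with a subalgebra that projects onto each remaining $\mk g_i$. Such a subalgebra is a direct sum of diagonals in disjoint families of isomorphic simple ideals. Each diagonal is $\theta$-stable, and each family has at least two members.

Consider one family, identified via its diagonal with $\mk g_1\otimes\R^k$. The inner product is that of $\mk g_1$ tensored with $\sum_j a_jt_jt_j'$, for some $a_j>0$. The normal space is $\mk p_1\otimes U$, where $U=\{t\in\R^k\mid\sum_j a_jt_j=0\}$. If $k\ge3$, there are orthogonal $t,t'\in U$ with $t_1t_1'\ne0$. Then $\mk p_1\otimes t$ and $\mk p_1\otimes t'$ are orthogonal $\mk h_o$-invariant subspaces that do not commute, which is impossible. So $k=2$, and the diagonal is a block of type (a).

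The factors of the first kind are saturated and hyperpolar by Lemma~\ref{lem:ext}. We may thus assume that $\mk g$ is simple and $\nu\neq0$.

\smallskip\noindent\textsc{Step 2}: \emph{either $\nu$ is a Lie triple system, or $H$ has the orbits of a block of type {\normalfont(b)}.} This is trivial if $\dim\nu=1$. If the cohomogeneity is one and $\dim\nu\ge2$, it follows from (B2), because the other orbits are the tubes around $H\cdot o$.

Let the cohomogeneity be at least two. Let $G^*$ be the simply connected compact group with Lie algebra $\mk k\oplus i\mk p$, and let $M^*$ be the simply connected compact dual of $M$. Denote by $H^*\subseteq G^*$ the connected subgroup with Lie algebra $\mk h^*=\mk h_o\oplus iT$.

We claim that $H^*$ is closed. The Lie algebra of its closure is $\theta$-stable and has its derived algebra in $\mk h^*$. So the orthogonal complement $\mk z$ of $\mk h^*$ in it is $\theta$-stable and centralizes $\mk h^*$. By \eqref{eq:NT}, $\mk z\cap\mk k=0$. If $iZ\in\mk z\cap i\mk p$, then $Z\in\nu$ commutes with $T$ and with $\mk h_o$. By Proposition~\ref{prop:slice}(b), it commutes with $\nu$ as well. Thus $[Z,\mk p]=0$ and $Z=0$, which proves the claim.

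The actions of $H$ and $H^*$ have equivalent slice representations at the base points, and hence the same cohomogeneity. The normal space $i\nu$ contains an abelian subspace of that dimension. So $H^*$ acts hyperpolarly on $M^*$ (see \cite[Sect.~2]{Ko17}). By (B1), it has the orbits of the fixed-point algebra of some involution $\tau$. Then $i\nu=\{X\in i\mk p\mid\tau X=-X\}$, so $\nu$ is a Lie triple system.

\smallskip\noindent\textsc{Step 3}: \emph{the reflective case.} If $T$ and $\nu$ are both Lie triple systems, the reflection of $\mk p$ in $T$ preserves the triple bracket. It therefore extends to an involution $\sigma\neq\mathrm{id}$ of $\mk g$ that commutes with $\theta$. Its fixed-point algebra is $N_{\mk k}(T)\oplus T=\mk h$, so $\mk h$ is a block of type (a).
\end{proof}

\section{The nilpotent construction in arbitrary cohomogeneity}\label{sec:nc}

In this section, we show that the subalgebras of nilpotent type contribute nothing new in cohomogeneity greater than one. In cohomogeneity one, the corresponding result is that of \cite[Sect.~6]{SS}. As in that paper, the root systems $\mathrm B_r$ and $\mathrm{BC}_r$ need separate attention, and we relate their root spaces by similar bracket computations.

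\begin{prop}\label{prop:nc}
Let $\mk g$ be simple, and let $\mk h=\mk h_{\alpha,\mk v}$ be of nilpotent type. Suppose that $H$ is saturated and acts hyperpolarly. Then $\mk h$ is $\theta$-stable or is a block of type {\normalfont(c)} or {\normalfont(d)}.
\end{prop}

\begin{proof}
Put $\Phi=\Lambda\setminus\{\alpha\}$ and abbreviate $\mk n^d=\mk n_\Phi^d$. Write $\mk w=\mk n^1\ominus\mk v$ and $\mk l_{\mk v}=N_{\mk l_\Phi}(\mk v)$. The algebra $\mk l_{\mk v}$ contains $\mk g'_\Phi$ and normalizes both $\mk v$ and $\mk w$.

If $M$ has rank one, sections are geodesics. So the representation of $H_o$ on $\nu\cong\mk v$ has cohomogeneity one, and $\mk h$ is of type (c). From now on, let the rank be at least two.

\smallskip\noindent\textsc{Step 1}: \emph{if $\mk w\ne0$, then $\Sigma$ is of type $\mathrm B_r$ or $\mathrm{BC}_r$ and $\alpha$ is the short simple root.} By Lemma~\ref{lem:lowest}, both $\mk v$ and $\mk w$ meet $\mk g_\alpha$ nontrivially. Suppose $\alpha$ has a neighbor $\beta\in\Phi$ with $|\beta|\le|\alpha|$. Then $2\ip\beta\alpha/\ip\alpha\alpha=-1$, so $[X,\mk g_\beta]=\mk g_{\alpha+\beta}$ for every nonzero $X\in\mk g_\alpha$, by Lemma~\ref{lem:sl2}(a). This gives $\mk g_{\alpha+\beta}\subseteq\mk v\cap\mk w$, which is absurd.

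So $\alpha$ is shorter than all of its neighbors. Apart from the case in the claim, this leaves only the short root of $\mathrm G_2$. For $\mk g_2^2$, we have $\dim\mk g_\alpha=1$. For $\mk g_2(\C)$, the space $\mk g_\alpha$ is a complex line on which $iH_\beta\in\mk g'_\Phi$ acts by a nonzero imaginary scalar, where $\Phi=\{\beta\}$. In neither case can $\mk g_\alpha$ meet both $\mk v$ and $\mk w$ nontrivially.

In particular, if $\alpha$ is the short simple root of $\mathrm G_2$, then $\mk v=\mk n^1$ and $\mk h$ is of type (d). We exclude this case for the rest of the proof.

\smallskip\noindent\textsc{Step 2}: \emph{$\mk n^d=0$ for $d\ge3$.} We first show that
\begin{equation}\label{eq:acute}
\ip\alpha\mu\ge0\quad\text{for all }\mu\in W_\Phi\alpha.
\end{equation}
Suppose $\ip\alpha\mu<0$. The roots $\alpha$ and $\mu\ne-\alpha$ have equal length, so $|\alpha-\mu|^2=3|\alpha|^2$. Hence $\alpha-\mu$ is neither zero nor a root, as $\alpha$ is not a short root of $\mathrm G_2$. By Lemma~\ref{lem:lowest}, there are nonzero vectors $X\in\mk v\cap\mk g_\alpha$ and $Y\in\mk v\cap\mk g_\mu$. The space $[\mk h_o,X]$ has no component in $\mk g_\mu$, so Proposition~\ref{prop:slice}(b) gives $[X-\theta X,Y-\theta Y]=0$. The component of degree two of this bracket is $[X,Y]$, which is nonzero by Lemma~\ref{lem:sl2}(a). This contradiction proves \eqref{eq:acute}.

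Suppose now that the coefficient of $\alpha$ in the highest root is at least $3$. Then either $\Sigma$ is of type $\mathrm E$, or $\alpha$ is an inner vertex of $\mathrm F_4$.

In type $\mathrm E$, \eqref{eq:gen} shows that every root of degree one other than $\alpha$ has the form $\lambda+\beta=s_\beta\lambda$, with $\lambda$ of degree one and $\beta\in\Phi$. By induction on the height, all roots of degree one lie in $W_\Phi\alpha$. Since $[\mk n^1,\mk n^1]=\mk n^2\ne0$, two of them add up to a root and so have negative inner product. This contradicts \eqref{eq:acute}.

In type $\mathrm F_4$, the vertex $\alpha$ has two mutually orthogonal neighbors $\beta$ and $\gamma$, joined to it by a single and a double edge. For $\mu=s_\beta s_\gamma\alpha$ we get $2\ip\mu\alpha/\ip\alpha\alpha=2-1-2<0$, again contradicting \eqref{eq:acute}.

\smallskip\noindent\textsc{Step 3}: \emph{$[\mk v,\mk w]=0$ and $[\theta\mk w,\mk w]\subseteq\mk l_{\mk v}$.} We may assume that $\mk w\ne0$. By Step 1, in the usual coordinates, $\Sigma_\Phi=\{e_i-e_j\mid i\neq j\}$ and the roots of degree one are $e_1,\dots,e_r$, with $r\ge2$. Write $\mk v_i=\mk v\cap\mk g_{e_i}$ and $\mk w_i=\mk w\cap\mk g_{e_i}$. For $i\ne j$ and nonzero $Z\in\mk g_{e_i-e_j}$, the map $\ad(Z)\colon\mk g_{e_j}\to\mk g_{e_i}$ is an isomorphism by Lemma~\ref{lem:sl2}(a). It preserves $\mk v$ and $\mk w$, so
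\begin{equation}\label{eq:move}
[Z,\mk v_j]=\mk v_i,\qquad[Z,\mk w_j]=\mk w_i.
\end{equation}
Let $X\in\mk v_i$ and $Y\in\mk w_j$ with $i\ne j$. The vector $[\theta X,Y]$ lies in $\mk g_{e_j-e_i}$. By \eqref{eq:adj}, it is orthogonal to that space, since $[X,\mk g_{e_j-e_i}]\subseteq\mk v$. Together with Lemma~\ref{lem:sl2}(b), this gives
\begin{equation}\label{eq:ij}
[\theta\mk v_i,\mk w_j]=[\mk v_i,\theta\mk w_j]=[\mk v_i,\mk w_j]=0\qquad(i\ne j).
\end{equation}
Next, let $X\in\mk v_i$ and $Y\in\mk w_i$. Choose $j\ne i$ and write $Y=[Z,Y']$ with $Y'\in\mk w_j$, as in \eqref{eq:move}. Then $[X,Z]=0$ because $2e_i-e_j$ is not a root, and $[X,Y']=0$ by \eqref{eq:ij}. Hence $[X,Y]=0$, and we have shown that $[\mk v,\mk w]=0$.

For $i\ne j$, we have $[\theta\mk w_j,\mk w_i]\subseteq\mk g_{e_i-e_j}\subseteq\mk l_{\mk v}$. An element of $[\theta\mk w_i,\mk w_i]$ annihilates $\mk v_j$ for all $j\ne i$, by \eqref{eq:ij}. It also centralizes $\mk a$ and so normalizes $\mk g_{e_i-e_j}$. By \eqref{eq:move}, it therefore normalizes $\mk v_i$, and so it lies in $\mk l_{\mk v}$.

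\smallskip\noindent\textsc{Step 4}: \emph{$\mk h$ is $\theta$-stable.} By Step 2, $\mk h=\mk l_{\mk v}\oplus\mk w\oplus\mk n^2$. Consider
\[
\mk h'=\theta\mk n^2\oplus\theta\mk w\oplus\mk l_{\mk v}\oplus\mk w\oplus\mk n^2 .
\]
From $[\mk v,\mk w]=0$ and \eqref{eq:adj}, we get $[\theta\mk w,\mk n^2]\subseteq\mk w$ and $[\theta\mk v,\mk n^2]\subseteq\mk v$. For $Z,Z'\in\mk n^2$ and $X\in\mk v$, we have $[Z',X]=0$, so
\[
[[\theta Z,Z'],X]=-[Z',[\theta Z,X]]\in[\mk n^2,\theta\mk v]\subseteq\mk v .
\]
Thus $[\theta\mk n^2,\mk n^2]\subseteq\mk l_{\mk v}$. These inclusions, their images under $\theta$, and Step 3 show that $\mk h'$ is a subalgebra. It is $\theta$-stable, contains $\mk h$, and has the same projection to $\mk p$. By Lemma~\ref{lem:sat}(a), $\mk h=\mk h'$.
\end{proof}

\begin{proof}[Proof of the Main theorem]
By Lemmas~\ref{lem:blocks} and~\ref{lem:ext}, every $H_\D$ acts hyperpolarly and has the stated cohomogeneity.

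Conversely, let $H$ act hyperpolarly. We may assume that it is a saturated subgroup of $G$. Since $G$ is transitive on the choices of $(o,\mk a,\Lambda)$, we can conjugate $H$ in $G$ so that \eqref{eq:split} holds for our fixed choice. By Proposition~\ref{prop:nc}, each $\mk h_\alpha$ is $\theta$-stable or is a block of type (c) or (d). Apply Proposition~\ref{prop:tg} to $\mk h_0$ and to the $\theta$-stable $\mk h_\alpha$. The ideals that it produces correspond to unions of connected components of $\Psi$. By Lemma~\ref{lem:ext}(a), $H$ has the same orbits as a group $H_1\cdots H_m\exp(V)N_\Psi$ in which each $H_i$ is transitive or given by a block. Lemma~\ref{lem:ext}(c) removes the transitive factors, and what remains is of the form $H_\D$.
\end{proof}

\section{The problem of congruence}\label{sec:cong}

For $p\in M$, identify $T_pM$ with the $(-1)$-eigenspace in $\mk g$ of the Cartan involution at $p$. The normal space of $H\cdot p$ at $p$ then becomes a subspace $\nu_p\subset\mk g$. Let $\mk j(H)$ be the subalgebra generated by all the $\nu_p$. It depends only on the orbits of $H$, and
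\[
\Ad(\psi)\mk j(H)=\mk j(\psi H\psi^{-1})\quad\text{for every }\psi\in I(M).
\]
In particular, $\mk j(H)$ is normalized by $\mk h$. We will recover $\Psi$ and $V$ from this invariant.

\begin{lem}\label{lem:jblock}
If $\mk h$ is a block, then $\mk j(H)=\mk g$.
\end{lem}

\begin{proof}
Let $\mk m$ be the normalizer of $\mk j(H)$. It contains both $\mk h$ and $\mk j(H)$. The normal space $\nu$ projects nontrivially to each simple ideal of $\mk g$, so it suffices to show that $\mk m=\mk g$.

For types (a) and (b), choose $o$ so that $\mk h$ is $\theta$-stable. Then $\mk m\supseteq T\oplus\nu=\mk p$, and we are done.

For types (c) and (d), we have $\mk h=\mk h_{\alpha,\mk v}$. Since $\mk j(H)$ contains $(1-\theta)\mk v$ and is normalized by $\mk a$, it contains $\mk v$ and $\theta\mk v$. Thus $\mk m$ contains $\mk g'_{\Lambda\setminus\{\alpha\}}$, $\mk n$, and $\theta X$ for some nonzero $X\in\mk g_\alpha$. By Lemma~\ref{lem:sl2}(c), it contains $\mk g_{-\alpha}$. So it contains $\mk g_{\pm\beta}$ for all $\beta\in\Lambda$, and these spaces generate $\mk g$.
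\end{proof}

\begin{prop}\label{prop:j}
Let $\D=(\Psi,H_\Psi,V)$ be a datum. Put $E=\mk a_\Psi\ominus V$ and
\[
\Theta=\{\alpha\in\Lambda\setminus\Psi\mid\alpha\perp\Psi,\ \alpha(E)=0\},\qquad\Xi=\Psi\cup\Theta.
\]
Then $\mk j(H_\D)=\mk g'_\Psi\oplus E\oplus\mk n_\Xi$. This subalgebra is normalized by $Q_\Xi$, and its normalizer in $\mk g$ is $\mk q_\Xi$.
\end{prop}

\begin{proof}
Put $\mk j_0=\mk g'_\Psi\oplus E\oplus\mk n_\Xi$. Since $\mk g'_\Xi=\mk g'_\Psi\oplus\mk g'_\Theta$ and $E\subseteq\mk a_\Xi$, the group $Q_\Xi$ normalizes $\mk j_0$. The normalizer of $\mk j_0$ in $\mk g$ is then $\mk q_{\Xi'}$ for some $\Xi'\supseteq\Xi$. If there were $\alpha\in\Xi'\setminus\Xi$, then $\mk g_\alpha\subseteq\mk j_0$ and Lemma~\ref{lem:sl2}(c) would give $\mk g_{-\alpha}\subseteq\mk j_0$, which is false. Hence $\Xi'=\Xi$.

For $p\in B_\Psi$, the space $\nu_p$ is the sum of $E$ and the normal spaces of the blocks; this is \eqref{eq:normal} after conjugation by an element of $G'_\Psi$. By Lemma~\ref{lem:jblock}, these spaces generate $\mk g'_\Psi\oplus E$. Every point of $M$ is the image of a point of $B_\Psi$ under an element of $H_\D\exp(E)\subseteq Q_\Xi$, and such an element normalizes both $H_\D$ and $\mk j_0$. Therefore
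\[
\mk g'_\Psi\oplus E\subseteq\mk j(H_\D)\subseteq\mk j_0.
\]
It follows that $\mk j(H_\D)$ is normalized by $\mk n=\mk n^\Psi\oplus\mk n_\Psi$. A simple root $\alpha\notin\Xi$ does not vanish on $\mk a^\Psi\oplus E\subseteq\mk j(H_\D)$, so $\mk g_\alpha\subseteq\mk j(H_\D)$. These root spaces generate $\mk n_\Xi$ as an ideal of $\mk n$. Hence $\mk j(H_\D)=\mk j_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group $F$ acts on the set of data, with $\varphi H_\D\varphi^{-1}=H_{\varphi\D}$. The sufficiency thus follows from Lemma~\ref{lem:ext}(a) and the equivariance of $\pi_{\Psi'}$.

Conversely, suppose that $\psi\in I(M)$ maps the orbits of $H_\D$ onto those of $H_{\D'}$. Since $G$ is transitive on the choices of $(o,\mk a,\Lambda)$, we can write $\psi=g\varphi$ with $g\in G$ and $\varphi\in F$. Replacing $\D$ by $\varphi\D$, we may assume that $\psi=g$. Then $\Ad(g)\mk j(H_\D)=\mk j(H_{\D'})$.

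Let $E,\Theta,\Xi$ and $E',\Theta',\Xi'$ be associated with the two data as in Proposition~\ref{prop:j}. Passing to normalizers gives $\Ad(g)\mk q_\Xi=\mk q_{\Xi'}$. Hence $\Xi=\Xi'$ and $g\in Q_\Xi$, which implies $\mk j(H_\D)=\mk j(H_{\D'})$. This common subalgebra $\mk j$ determines $\Psi=\{\alpha\in\Lambda\mid\mk g_{-\alpha}\subseteq\mk j\}$ and $E=\mk j\cap\mk a_\Psi$. So $\Psi=\Psi'$ and $V=V'$.

The group $K_0\subseteq F$ fixes $\Psi$ and $V$. After absorbing an element of $K_0$ into $\varphi$, we may assume that $g$ lies in
\[
P=G'_\Xi A_\Xi N_\Xi=G'_\Psi G'_\Theta A_\Xi N_\Xi .
\]
This group also contains $H_\D$ and $H_{\D'}$. Compose $\pi_\Xi$ with the projection $B_\Psi\times B_\Theta\times A_\Xi\to B_\Psi$. The resulting map $M\to B_\Psi$ is $P$-equivariant, with $G'_\Theta A_\Xi N_\Xi$ acting trivially on $B_\Psi$. It sends the orbits of $H_\D$ onto those of $H_\Psi$, and the orbits of $H_{\D'}$ onto those of $H'_\Psi$. The $G'_\Psi$-factor of $g$ therefore maps the orbits of $H_\Psi$ onto those of $H'_\Psi$.
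\end{proof}

\end{document}
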